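\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\ps}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{On the null controllable states of the Kolmogorov equation\\ with bounded velocities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the states that can be steered to zero for the Kolmogorov operator $\partial_t+v\cdot\nabla_x-\Delta_v$, with $x$ in a torus, $v$ in the unit ball, Dirichlet conditions, and a control supported in an arbitrary open set. Let $O$ be the projection of this set on the space of positions. In every dimension and in every time, a state is null controllable if its support in $x$ lies in $O$, and only if it lies in $\overline O$. Thus the equation is never null controllable when the control misses an open set of positions, although it is approximately controllable as soon as the finite speed of propagation allows it. The obstruction is a backward uniqueness property which is local in $x$. Its proof combines a Gaussian Carleman weight translated into the complex domain, a dilation multiplier and Cauchy's formula.
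\end{abstract}

\section{Introduction}

{\bf Setting.} This article studies which initial data of the Kolmogorov equation can be driven to rest when the velocities are bounded. Let $d\geq1$, let $V$ be the open unit ball of $\R^d$, and set $\T^d=(\R/2\pi\mathbb Z)^d$ and $\Omega=\T^d\times V$. Given $T>0$ and a nonempty open set $\omega\subset\Omega$, we consider
\begin{equation}\label{Eq-Control}
\left\{\begin{array}{ll}
\partial_tu+v\cdot\nabla_xu-\Delta u=\mathbf 1_\omega h&\hbox{in }(0,T)\times\Omega,\\
u=0&\hbox{on }(0,T)\times\T^d\times\partial V,\\
u(0)=u_0&\hbox{in }\Omega.
\end{array}\right.
\end{equation}
Throughout, functions are complex valued, $\Delta$ and $\nabla$ without subscript act on $v$, and $\partial^\alpha$ denotes a derivative in $(t,x)$. For $u_0\in L^2(\Omega)$ and $h\in L^2((0,T)\times\omega)$, Fourier series in $x$ give a unique solution in $C([0,T];L^2(\Omega))\cap L^2((0,T)\times\T^d;H^1_0(V))$. The energy inequality on cones shows that its support in $x$ spreads with speed at most $1$.

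We are interested in the space of null controllable states
\[
\mathscr N(T)=\{u_0\in L^2(\Omega)\ |\ u(T)=0\hbox{ for some }h\in L^2((0,T)\times\omega)\}.
\]
We denote by $O$ the projection of $\omega$ on $\T^d$, and by $\supp_xu_0$ the support of $u_0$ viewed as a function from $\T^d$ to $L^2(V)$.

\medskip
\noindent{\bf Main results.} Our main result is the following.

\begin{theorem}\label{Thm-Main}
For every $T>0$,
\begin{equation}\label{Inclusions}
\{u_0\in L^2(\Omega)\ |\ \supp_xu_0\subset O\}\ \subset\ \mathscr N(T)\ \subset\ \{u_0\in L^2(\Omega)\ |\ \supp_xu_0\subset\overline O\}.
\end{equation}
In particular, \eqref{Eq-Control} is null controllable in every time if $O=\T^d$, and it is null controllable in no time if $\overline O\neq\T^d$.
\end{theorem}

The theorem does not decide the case of a dense projection $O\neq\T^d$. We show in Section \ref{Sec-Dense} that no criterion involving only $O$ can do so.

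The second inclusion comes from a local property of the equation. To state it, we consider more generally a smooth bounded domain $V\subset\R^d$, a drift $b\in C^1(\overline V;\R^n)$, and the equation
\begin{equation}\label{Eq-General}
\partial_tu+b(v)\cdot\nabla_xu-\Delta u=0 .
\end{equation}
A \emph{solution} in an open set $\mathcal O\subset\R\times\R^n$ is a function $u\in L^2_{loc}(\mathcal O;H^1_0(V))$ satisfying \eqref{Eq-General} in $\mathscr D'(\mathcal O\times V)$. No condition is imposed on $\partial\mathcal O$, and $\supp u$ is understood as a subset of $\mathcal O$.

\begin{theorem}\label{Thm-BU}
Let $V$ be the unit ball and $b(v)=v$. Let $x_0\in\R^d$, $\rho,T>0$, $\lambda\in[0,1]$, and
\[
\mathcal D=\{(t,x)\ |\ t>0,\ |x-x_0|<\rho+\lambda(T-t)_+\}.
\]
Then a solution in $\mathcal D$ which vanishes for $t>T$ vanishes identically.
\end{theorem}

A solution which is continuous in time and is zero on a ball at time $T$ can be extended by zero above this ball. The case $\lambda=0$ therefore says that a solution cannot be switched off in a ball of positions, however small, by acting outside this ball, for however long. The case $\lambda=1$ shows that approximate controllability behaves in the opposite way.

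\begin{corollary}\label{Cor-Approx}
The closure in $L^2(\Omega)$ of the set of states $u(T)$ reachable from $u_0=0$ is the space of functions vanishing almost everywhere outside $\{\dist(x,O)<T\}\times V$. Hence \eqref{Eq-Control} is approximately controllable in time $T>0$ if and only if $T\geq\max_x\dist(x,O)$.
\end{corollary}

Theorem \ref{Thm-BU} will be deduced from a result with one position variable, proved in Section \ref{Sec-Planar}.

\begin{theorem}\label{Thm-Planar}
Let $n=1$, let $V\subset\R^d$ be a smooth bounded domain with outer normal $\nu$, and assume that
\begin{equation}\label{Hyp}
v\cdot\nu\geq0\ \hbox{ on }\partial V,\qquad b(v)\,v\cdot\nabla b(v)>0\ \hbox{ on }\{v\in\overline V\ |\ b(v)\neq0\}.
\end{equation}
Then, for any open interval $I$, a solution of \eqref{Eq-General} in $(0,\infty)\times I$ which vanishes for large $t$ vanishes identically.
\end{theorem}

The proof has points in common with the scheme used by Dard\'e and Ervedoza \cite{DE} to describe the reachable set of the heat equation. Their Carleman weight comes from a Gaussian translated into the complex plane, and they obtain coercivity from the multiplier $x\partial_x$. They then conclude with Cauchy's formula, for which fast oscillations in time are essential.

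Here we integrate $u$ against a Gaussian weight translated by $(i\theta,iy)$ in $(t,x)$, which oscillates fast in time when $\theta\neq0$. As a function of $(\theta,y,v)$, the result solves a transport--Schr\"odinger equation which conserves mass, up to a negligible source. If the support of $u$ has a receding front, the Gaussian keeps this mass near $y=0$ in the frame of the front. On the other hand, Cauchy's formula localizes its energy, and the multiplier $v\cdot\nabla$ then forces its center to move. The mass must therefore be exponentially small, and this excludes the front.

The first inclusion in \eqref{Inclusions} follows by duality from an estimate for the adjoint equation
\begin{equation}\label{Eq-Adjoint}
\partial_t\varphi+v\cdot\nabla_x\varphi+\Delta\varphi=0,
\end{equation}
which is also local in $(t,x)$.

\begin{lemma}\label{Lem-Obs}
Let $V$ be the unit ball, $V_0\subset V$ a nonempty open set, and $\mathcal O\subset\R^{1+d}$ a bounded open set. There is $C>0$ such that, for all $\varphi\in L^2(\mathcal O;H^1_0(V))$ solving \eqref{Eq-Adjoint} and all $\psi\in C_c^\infty(\mathcal O)$ with
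$[\psi]:=\sup_\alpha\norm{\partial^\alpha\psi}_\infty(|\alpha|!)^{-5/3}<\infty$,
\[
\Big\Vert\int_{\mathcal O}\psi\,\varphi\,dt\,dx\Big\Vert_{L^2(V)}\leq C\,[\psi]\,\norm{\varphi}_{L^2(\mathcal O\times V_0)}.
\]
\end{lemma}

\medskip
\noindent{\bf Scientific context.} The study of the null controllability of the Kolmogorov equation goes back to Beauchard and Zuazua \cite{BZ}. In the whole phase space, Le Rousseau and Moyano \cite{LRM} obtained it in any time from sets whose projection on the positions need not be dense.

For bounded velocities, the closest work is that of Beauchard \cite{B}, where $d=1$. Under periodic-type boundary conditions she proved null controllability in any time from any open set. Under Dirichlet conditions she proved it for the strips $\omega=\T\times(a_1,a_2)$, which are adapted to Fourier series in $x$. Other drifts are treated in translation invariant geometries in \cite{B,BHHR,DR}. For the related Grushin equation, non-rectangular control sets are studied in \cite{DK}.

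Koenig \cite{K} proved that the equation with drift $v^2$ is never null controllable when the control misses an interval of positions. His proof uses weakly damped wave packets which stay at rest near $v=0$. For the drift $v$, the weakly damped packets sit at $v=\pm1$ and travel at unit speed, so that they only exclude short times. To our knowledge, it was open, even for $d=1$, whether \eqref{Eq-Control} is null controllable in large time from such sets. Theorem \ref{Thm-Main} answers this question negatively. It also extends Beauchard's positive result to all open sets with full projection, in all dimensions.

Backward uniqueness without boundary conditions is known for the heat equation in some unbounded domains, see \cite{ESS,DE2}. It fails in bounded domains, by null controllability. In Theorem \ref{Thm-BU}, both the positions and the velocities are bounded.

Several tools below are borrowed from elsewhere. Gaussian regularization was used in unique continuation by Robbiano \cite{R} and Tataru \cite{T}, and the Phragm\'en--Lindel\"of argument of Section \ref{Sec-PL} follows \cite{T,H}. The proof of Lemma \ref{Lem-Obs} combines the passage to an elliptic equation of Lebeau and Robbiano \cite{LR} with a transmutation kernel given by a Gevrey series, in the spirit of \cite{EZ,MRR}. The reduction of Section \ref{Sec-Main} is akin to the inversion of Radon transforms by spherical harmonics \cite{CQ}.

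\medskip
\noindent{\bf Outline.} Theorem \ref{Thm-Planar} is proved in Section \ref{Sec-Planar}. Section \ref{Sec-Duality} contains the proofs of Lemma \ref{Lem-Obs} and of the first inclusion in \eqref{Inclusions}. Section \ref{Sec-Main} proves Theorem \ref{Thm-BU}, and with it the second inclusion and Corollary \ref{Cor-Approx}. Section \ref{Sec-Further} discusses the limits of these results.

\section{Proof of Theorem \ref{Thm-Planar}}\label{Sec-Planar}

\subsection{Strategy}

We call a solution \emph{regular} if it belongs to $C^\infty(\mathcal O;H^2\cap H^1_0(V))$. By elliptic regularity in $v$, the convolution of a solution with a test function of $(t,x)$ is a regular solution, on a slightly smaller set.

\begin{proposition}\label{Prop-Local}
Let $u$ be a regular solution of \eqref{Eq-General} in a neighborhood $\mathcal U$ of the origin, and let $K\geq0$. Assume that one of the following holds:
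\begin{itemize}
\item[(a)] $n\geq1$ and $\supp u\subset\{t\leq K|x|^2\}$;
\item[(b)] $n=1$, \eqref{Hyp} holds, and $\supp u\subset\{x\geq ct-Kt^2\}$ for some $c>0$.
\end{itemize}
Then $u$ vanishes near the origin.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Thm-Planar}]
After a convolution and a translation in time, we may assume that $u$ is regular and vanishes for $t>T$. Suppose that $(t_0,x_0)\in\supp u$. Choose $\rho>0$ with $[x_0-\rho,x_0+\rho]\subset I$, and $k>T/\rho^2$.

On the compact set $\supp u\cap\{t\geq t_0,\ |x-x_0|\leq\rho\}$, the function $t-k(x-x_0)^2$ attains its maximum $t_1\geq t_0$ at some point $(t_*,x_*)$, and $|x_*-x_0|<\rho$. Near this point, $\supp u\subset\{t\leq t_1+k(x-x_0)^2\}$.

If $x_*=x_0$, this is situation (a) after a translation. If $x_*>x_0$, the condition reads locally $x\geq x_0+\sqrt{(t-t_1)/k}$, which gives situation (b). The case $x_*<x_0$ reduces to the previous one by $(x,b)\mapsto(-x,-b)$, which preserves \eqref{Hyp}. In each case $(t_*,x_*)\notin\supp u$, a contradiction.
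\end{proof}

We now introduce the weight. In case (a) we set $\beta=b$. In case (b) we take $x-ct$ as the new position variable and set $\beta=b-c$, so that $\supp u\subset\{x\geq-Kt^2\}$. In both cases $u$ solves \eqref{Eq-General} with drift $\beta$. Put $\beta_0=\norm{\beta}_\infty$ and $M=2K+1$. For $L>0$ to be chosen, let
\[
\Psi(t,x)=t+Lt^2-M\,x\cdot x\quad\hbox{in case (a)},\qquad
\Psi(t,x)=-x+Lx^2-Mt^2\quad\hbox{in case (b)}.
\]
Let $\chi\in C_c^\infty(\mathcal U)$ be equal to $1$ near the origin and supported in $\{|(t,x)|\leq1/(2L)\}$. On $\supp(\chi u)$ we have
\begin{equation}\label{Psi-Neg}
\Psi\leq-|t|/2-|x|^2\quad\hbox{in case (a)},\qquad \Psi\leq-|x|/2-t^2\quad\hbox{in case (b)}.
\end{equation}
Indeed, in case (b), $-x+Lx^2\leq-x+|x|/2\leq2Kt^2-|x|/2$, and case (a) is symmetric. Hence there is $\delta>0$, depending only on $\chi$, such that $\Psi\leq-\delta$ on $\supp u\cap\supp\nabla_{t,x}\chi$.

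For real $N\geq1$ and $f\in C_c^\infty(\R^{1+n};L^2(V))$, we define the entire function
\[
\mathcal Tf(\theta,y)=\iint e^{N\Psi(t-i\theta,\,x-iy)}f(t,x)\,dt\,dx .
\]
With $D=-i\partial$, integration by parts gives $\mathcal T\partial_t=D_\theta\mathcal T$ and $\mathcal T\nabla_x=D_y\mathcal T$. Therefore $G=\mathcal T(\chi u)$ and $F=\mathcal T((\partial_t\chi+\beta\cdot\nabla_x\chi)u)$ satisfy
\begin{equation}\label{Eq-G}
D_\theta G+\beta\cdot D_yG-\Delta G=F,\qquad G|_{\partial V}=0.
\end{equation}
For real $(\theta,y)$, this yields the conservation law
\begin{equation}\label{Conservation}
\partial_\theta\int_V|G|^2\,dv+\mathrm{div}_y\int_V\beta|G|^2\,dv=2\Re\int_ViF\,\overline G\,dv .
\end{equation}
Still for real $(\theta,y)$, we have
\begin{equation}\label{Gauss-Bounds}
\norm{G(\theta,y)}_{L^2(V)}\leq C_ue^{NQ(\theta,y)},\qquad
\norm{F(\theta,y)}_{L^2(V)}\leq C_ue^{N(Q(\theta,y)-\delta)},
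\end{equation}
where $Q=M|y|^2-L\theta^2$ in case (a) and $Q=M\theta^2-Ly^2$ in case (b). Constants written $C_u$ may depend on $u$ but not on $N$. We write $B_r$ for the ball of radius $r$ centered at the origin.

\begin{lemma}\label{Lem-Small}
One can choose $L$, and then $r>0$ with $(M+1)r^2\leq\delta$, both independent of $u$, such that
\[
\norm{G(0,\cdot)}_{L^2(B_r\times V)}=O(e^{-Nr^2})\quad\hbox{as }N\to\infty .
\]
\end{lemma}

\subsection{Proof of Proposition \ref{Prop-Local}}\label{Sec-PL}

Each $\partial^\alpha u$ is a regular solution with the same support property, so Lemma \ref{Lem-Small} applies to it with the same $r$. The difference $\partial^\alpha(\chi u)-\chi\partial^\alpha u$ is supported in $\{\Psi\leq-\delta\}$, so its transform is $O(e^{N(Mr^2-\delta)})$ on $\{0\}\times B_r$. Hence every $D^\alpha_{\theta,y}G(0,\cdot)$ is $O(e^{-Nr^2})$ in $L^2(B_r\times V)$. By Sobolev's embedding in $y$,
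\[
\iint\partial^\alpha(e^{N\Psi})\,\chi u\,dt\,dx=(-1)^{|\alpha|}D^\alpha_{\theta,y}G(0,0)=O(e^{-Nr^2})\quad\hbox{in }L^2(V).
\]
Let $p(t,x)$ be a polynomial. The gradient of $\Psi$ is an invertible affine map. By induction on the degree, $pe^{N\Psi}$ is therefore a finite combination of the functions $\partial^\alpha(e^{N\Psi})$, with coefficients polynomial in $1/N$. Thus $\iint pe^{N\Psi}\chi u=O(e^{-Nr^2})$.

It follows that
\[
\Phi(z)=\iint_{\{\Psi>-r^2\}}e^{z(\Psi+r^2)}\,p\,\chi u\,dt\,dx
\]
is bounded on $\R_+$. It is also entire, of exponential type, and bounded for $\Re z\leq0$. By the Phragm\'en--Lindel\"of principle in the two remaining quadrants, it is bounded, hence constant. Since $\Phi(z)\to0$ as $z\to-\infty$, we get $\Phi(0)=0$. As $p$ is arbitrary, $\chi u=0$ on $\{\Psi>-r^2\}$, which is a neighborhood of the origin. \qed

\subsection{Proof of Lemma \ref{Lem-Small} in case (a)}

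Take $L=M(1+\beta_0)^2+2$ and $r>0$ with $Lr^2\leq\delta$. Integrating \eqref{Conservation} on the balls $B_{r+\beta_0\theta}$, for $0\leq\theta\leq r$, we obtain with $r'=(1+\beta_0)r$
\[
\norm{G(0,\cdot)}_{L^2(B_r\times V)}\leq\norm{G(r,\cdot)}_{L^2(B_{r'}\times V)}+\int_0^r\norm{F(\theta,\cdot)}_{L^2(B_{r'}\times V)}\,d\theta .
\]
By \eqref{Gauss-Bounds}, both terms on the right are $O(e^{-2Nr^2})$. \qed

\subsection{Proof of Lemma \ref{Lem-Small} in case (b)}

Where $\beta=0$ we have $b=c>0$, and thus $v\cdot\nabla b>0$ by \eqref{Hyp}. By compactness, there are $\Lambda_1,\Lambda_2>0$ such that
\begin{equation}\label{Escape}
\Lambda_1\,v\cdot\nabla b+\Lambda_2\,\beta^2\geq1\quad\hbox{on }\overline V .
\end{equation}
We set
\[
C_0=2\Lambda_1+\beta_0\Lambda_2,\qquad L=16\,C_0^2\,(M+2),
\]
and we consider $r>0$ with $(4M+2)r^2\leq\delta$. Below, $C_1$ denotes constants depending only on $V$, $b$, $c$ and $K$, and in particular not on $r$, $u$ or $N$. Norms and scalar products are those of $L^2(\R_y\times V)$. The Gaussian decay in $y$ of $G$ and of its derivatives justifies the integrations by parts.

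Let $a=\norm{G(0)}$. We assume that
\begin{equation}\label{Absurd}
a\geq e^{-Nr^2}\quad\hbox{along a sequence }N\to\infty,
\end{equation}
and we show that this is impossible if $r$ is below a threshold independent of $u$. The symbols $o(\cdot)$ and $O(\cdot)$ refer to this sequence, with $u$ and $r$ fixed, and are uniform in $\theta$.

\smallskip
\noindent\emph{Step 1: the mass and its center.} For $|\theta|\leq2r$, \eqref{Gauss-Bounds} gives $\norm F+\norm{yF}\leq C_ue^{-2Nr^2}=o(a)$. Set $Y(\theta)=\ps{yG}{G}$. Then \eqref{Conservation} yields
\begin{equation}\label{Mass}
\norm{G(\theta)}=(1+o(1))\,a,\qquad Y'(\theta)=\ps{\beta G}{G}+o(a^2)\qquad(|\theta|\leq2r).
\end{equation}
Let $y_0=r/(4C_0)$, so that $Ly_0^2=(M+2)r^2$. For $0\leq\theta\leq r$, by \eqref{Gauss-Bounds}, the region $|y|>y_0$ contributes at most $C_ue^{-4Nr^2}=o(a^2)$ to $Y(\theta)$. Hence
\begin{equation}\label{Pinned}
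|Y(\theta)|\leq\Big(\frac r{4C_0}+o(1)\Big)a^2\qquad(0\leq\theta\leq r).
\end{equation}

\smallskip
\noindent\emph{Step 2: Cauchy's formula.} We claim that
\begin{equation}\label{Frequencies}
\norm{D_\theta G}+\norm{(D_y-N)G}\leq C_1\,rNa\qquad(0\leq\theta\leq r)
\end{equation}
for large $N$. We use the following fact. Let $\Phi$ be an entire function with values in a Hilbert space, and let $\mu\geq1$. If $\norm\Phi\leq A$ on $[-r,r]$ and $\norm\Phi\leq Ae^\mu$ on $\{|z|\leq r\}$, then
\begin{equation}\label{Bernstein}
\norm{\Phi'(0)}\leq2e\mu A/r .
\end{equation}
Indeed, the harmonic measure of the semicircle in a half-disc is $\frac2\pi|\arg\frac{r+z}{r-z}|$, which is at most $2|z|/r$ for $|z|\leq r/2$. Since $\log\norm\Phi$ is subharmonic, $\norm\Phi\leq eA$ on the circle $|z|=r/(2\mu)$. Cauchy's formula on this circle gives \eqref{Bernstein}.

We apply this to
\[
\Phi_1(z)=G(\theta+z,\cdot),\qquad\Phi_2(z)=e^{-iNz}G(\theta,\cdot+z).
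\]
By \eqref{Mass}, both are bounded by $A=2a$ on $[-r,r]$. On $\supp(\chi u)$, \eqref{Psi-Neg} gives $\Psi\leq-Lx^2-t^2$. Hence, for real $s$,
\[
\Psi(t+s,x)\leq-t^2-2Mts\leq M^2s^2,\qquad
\Psi(t,x+s)+s\leq-Lx^2+2Lxs+Ls^2\leq2Ls^2 .
\]
Taking $s=\Im z$, we find for $|z|\leq r$
\[
\norm{\Phi_1(z)}\leq C_ue^{4M^2Nr^2},\qquad\norm{\Phi_2(z)}\leq C_ue^{(M+2L)Nr^2}.
\]
By \eqref{Absurd}, we may take $\mu=(4M^2+2L+2)Nr^2$ for large $N$, and \eqref{Frequencies} follows.

\smallskip
\noindent\emph{Step 3: multipliers.} Let $0\leq\theta\leq r$. We write $\mathcal E$ for any quantity whose modulus is at most $(C_1r+o(1))Na^2$. By \eqref{Eq-G} and \eqref{Frequencies},
\[
\norm{-\Delta G+N\beta G}\leq(C_1r+o(1))Na .
\]
Taking the scalar product of $-\Delta G+N\beta G$ with $G$ and using \eqref{Mass}, we get
\begin{equation}\label{Mult-1}
\norm{\nabla G}^2=-N\ps{\beta G}{G}+\mathcal E=-NY'+\mathcal E .
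\end{equation}
In particular $\norm{\nabla G}=O(\sqrt N\,a)$. The scalar product with $\beta G$ then gives
\begin{equation}\label{Mult-2}
N\norm{\beta G}^2\leq\beta_0\norm{\nabla G}^2+\mathcal E .
\end{equation}

Now let $Z=v\cdot\nabla+d/2$, which is skew-symmetric on $H^1_0(V)$, and let $S(\theta)=\Im\ps{G}{ZG}$. Note that $\norm{ZG}=O(\sqrt N\,a)$, so that $S=o(Na^2)$. Integrations by parts give
\[
2\Re\ps{D_\theta G}{ZG}=S',\qquad 2\Re\ps{\beta D_yG}{ZG}=-\ps{(v\cdot\nabla b)D_yG}{G}.
\]
Moreover, by Rellich's identity and \eqref{Hyp},
\[
2\Re\ps{-\Delta G}{ZG}=2\norm{\nabla G}^2-\int_\R\int_{\partial V}(v\cdot\nu)\,|\partial_\nu G|^2\leq2\norm{\nabla G}^2 .
\]
We take the scalar product of \eqref{Eq-G} with $ZG$, and we use \eqref{Frequencies} to replace $D_y$ by $N$ in $\ps{(v\cdot\nabla b)D_yG}{G}$. This yields
\begin{equation}\label{Mult-3}
N\ps{(v\cdot\nabla b)G}{G}\leq S'+2\norm{\nabla G}^2+\mathcal E .
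\end{equation}

\smallskip
\noindent\emph{Step 4: conclusion.} Combining \eqref{Escape} with \eqref{Mult-1}--\eqref{Mult-3}, we obtain
\[
N\norm G^2\leq\Lambda_1S'+C_0\norm{\nabla G}^2+\mathcal E=\Lambda_1S'-C_0NY'+\mathcal E .
\]
We integrate over $(0,r)$ and divide by $Na^2$. By \eqref{Mass} and \eqref{Pinned},
\[
r\leq\frac r2+C_1r^2+o(1).
\]
This is false if $C_1r\leq1/4$. For such $r$, we thus have $a<e^{-Nr^2}$ for all large $N$. \qed

\section{Duality results}\label{Sec-Duality}

In this section and the next one, $V$ is the unit ball and $b(v)=v$.

\subsection{Proof of Lemma \ref{Lem-Obs}}

We write the transport field with positive coefficients:
\[
\partial_t+v\cdot\nabla_x=\sum_{j=0}^da_j(v)X_j,
\]
where $X_0=\partial_t-2\sum_{j\geq1}\partial_{x_j}$ and $a_0=1$, while $X_j=\partial_{x_j}$ and $a_j=v_j+2$ for $j\geq1$. We normalize $[\psi]=1$ and define, for $s\in\R^{d+1}$,
\[
k(s,t,x)=\sum_{\alpha\in\mathbb N^{d+1}}\frac{(-1)^{|\alpha|}s^{2\alpha}}{(2\alpha)!}\,X^\alpha\psi(t,x).
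\]
Since $(2\alpha)!\geq(|\alpha|!)^2(d+1)^{-2|\alpha|}$, the series converges with all its derivatives, and
\begin{equation}\label{Growth-k}
|k(s,t,x)|\leq\sum_{m\geq0}C^{m+1}|s|^{2m}(m!)^{-1/3}\leq Ce^{C|s|^6}.
\end{equation}
Moreover $k(0,\cdot)=\psi$, $\supp k(s,\cdot)\subset\supp\psi$, and $\partial_{s_j}^2k=-X_jk$. By \eqref{Eq-Adjoint}, the function $H(s)=\int_{\mathcal O}k(s,\cdot)\,\varphi\,dt\,dx$, which belongs to $C^\infty(\R^{d+1};H^1_0(V))$, solves the uniformly elliptic equation
\begin{equation}\label{Eq-Elliptic}
\Delta H+\sum_{j=0}^da_j(v)\,\partial^2_{s_j}H=0\quad\hbox{in }\R^{d+1}\times V .
\end{equation}

Let $Q_R=(-R,R)^{d+1}$. We use the classical propagation of smallness: there are $C>0$ and $\kappa\in(0,1)$ such that every solution of \eqref{Eq-Elliptic} vanishing for $v\in\partial V$ satisfies
\begin{equation}\label{Smallness}
\norm H_{L^2(Q_1\times V)}\leq C\norm H_{L^2(Q_1\times V_0)}^{\kappa}\norm H_{L^2(Q_3\times V)}^{1-\kappa}.
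\end{equation}
Indeed, the odd extension of $H$ under the radial reflection $|v|\mapsto2-|v|$ solves an elliptic equation in divergence form with Lipschitz coefficients for $|v|<3/2$. So \eqref{Smallness} is the interior estimate of \cite[Section 5]{ARRV}; see also \cite{LR}.

By elliptic regularity, $\norm{H(0)}_{L^2(V)}\leq C\norm H_{L^2(Q_1\times V)}$, so it suffices to bound the latter norm. If $\varphi=0$ on $\mathcal O\times V_0$, it is zero by \eqref{Smallness}. Otherwise, we normalize $\norm\varphi_{L^2(\mathcal O\times V_0)}=1$ and set $m_j=\log^+\norm H_{L^2(Q_{2j+1}\times V)}$. We cover $Q_{2j+1}$ by translates of $Q_1$ and apply \eqref{Smallness} to each of them. Together with \eqref{Growth-k}, this gives
\[
m_j\leq C(1+j)^6+(1-\kappa)\,m_{j+1},\qquad m_j\leq C_\varphi(1+j)^6,
\]
where $C$ does not depend on $\varphi$ or $\psi$. Iterating, $m_0\leq C\sum_j(1-\kappa)^j(1+j)^6<\infty$. \qed

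\subsection{Gevrey regularity of free solutions}

\begin{lemma}\label{Lem-Gevrey}
Let $u$ solve \eqref{Eq-Control} with $h=0$, and let $t_1>0$. There is $C>0$ such that
\[
\norm{\partial^\alpha u(t)}_{L^2(\Omega)}\leq C^{1+|\alpha|}(|\alpha|!)^{3/2}\norm{u_0}_{L^2(\Omega)}\quad\hbox{for all }\alpha\hbox{ and all }t\geq t_1 .
\]
\end{lemma}

\begin{proof}
For $\xi\in\mathbb Z^d$, let $A_\xi=-\Delta+i\xi\cdot v$ with Dirichlet conditions. We first show that
\begin{equation}\label{Dissipation}
\norm{e^{-tA_\xi}}\leq Ce^{-c|\xi|^{2/3}t}.
\end{equation}
This decay rate is known, see \cite{B} for $d=1$, and we include the usual hypocoercivity argument. By rotation, scaling and iteration, it is enough to prove that $\norm{e^{-A}}\leq q<1$ for $A=-\Delta+iv_1$ on a ball of any radius, with $q$ independent of the radius.

Let $f(t)=e^{-tA}f_0$, with $f_0\in H^2\cap H^1_0$ and $\norm{f_0}=1$, and let $J=\Re\ps{if}{\partial_{v_1}f}$. Then $|J|\leq\norm{\nabla f}$ and
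\[
\frac d{dt}\norm f^2=-2\norm{\nabla f}^2,\quad
\frac d{dt}\norm{\nabla f}^2=-2\norm{\Delta f}^2-2J,\quad
J'=2\Re\ps{i\Delta f}{\partial_{v_1}f}-\norm f^2 .
\]
Set $\eta^2=\int_0^1\norm{\nabla f}^2dt$, so that $\norm{f(1)}^2=1-2\eta^2$. Multiplying the second identity by $t$ gives $\int_0^1t\norm{\Delta f}^2dt\leq\eta^2/2+\eta\leq1$. Multiplying the third one by $t(1-t)$ then gives $\norm{f(1)}^2/6\leq3\eta$. Thus $\eta$ is bounded below by an absolute constant, which proves \eqref{Dissipation}.

Next, $e^{-zA_\xi}$ is holomorphic for $\Re z>0$, with norm at most $e^{|\xi||\Im z|}$. Let $\langle\xi\rangle=1+|\xi|$ and $t\geq t_1$. We factor out $e^{-t_1A_\xi/2}$ and use \eqref{Dissipation}. For $\varepsilon>0$ small enough, this gives $\norm{e^{-zA_\xi}}\leq Ce^{-c'\langle\xi\rangle^{2/3}}$ on the circle $|z-t|=\varepsilon\langle\xi\rangle^{-1/3}$. By Cauchy's formula,
\[
|\xi|^l\norm{\partial_t^je^{-tA_\xi}}\leq C\,j!\,\varepsilon^{-j}\langle\xi\rangle^{l+j/3}e^{-c'\langle\xi\rangle^{2/3}}\leq C^{1+j+l}((j+l)!)^{3/2}.
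\]
The lemma follows from Parseval's identity.
\end{proof}

\subsection{Proof of the first inclusion in \eqref{Inclusions}}

Assume that $\supp_xu_0\subset O$. Let $\varphi$ be the solution of \eqref{Eq-Adjoint} on $(0,T)\times\Omega$, with Dirichlet conditions and final datum $\varphi_T\in L^2(\Omega)$. Solutions of \eqref{Eq-Control} satisfy
\begin{equation}\label{Duality}
\int_\Omega u(T)\varphi_T=\int_\Omega u_0\,\varphi(0)+\int_0^T\!\!\int_\omega h\,\varphi .
\end{equation}
By the Hahn--Banach theorem, it is therefore enough to prove that
\begin{equation}\label{Goal}
\Big|\int_\Omega u_0\,\varphi(0)\Big|\leq C\norm\varphi_{L^2((0,T)\times\omega)},
\end{equation}
with $C$ independent of $\varphi_T$.

Let $u$ now be the free solution. By the finite speed of propagation, there is $t_0\in(0,T)$ such that $\supp_xu(t)$ stays in a compact subset of $O$ for $t\leq t_0$. We cover this subset by finitely many small open cubes $I_j$ such that $I_j\times V_j\subset\omega$ for some nonempty open sets $V_j$. We take a subordinate partition of unity $(\chi_j)$ and a function $\zeta\in C_c^\infty(0,t_0)$ with integral $1$, all of Gevrey class $3/2$. Since $\int_\Omega u(t)\varphi(t)$ is constant,
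\[
\int_\Omega u_0\,\varphi(0)=\sum_j\int_0^T\!\!\int_\Omega g_j\,\varphi,\qquad g_j=\zeta(t)\chi_j(x)\,u .
\]
Fix $j$. The function $g_j$ has compact support in the box $\mathcal O=(0,T)\times I_j$. By Lemma \ref{Lem-Gevrey}, its Fourier series on this box, $g_j=\sum_ke^{ik\cdot(t,x)}c_k(v)$, satisfies $\norm{c_k}_{L^2(V)}\leq Ce^{-c|k|^{2/3}}$.

Let $\tilde\chi\in C_c^\infty(\mathcal O)$ be of Gevrey class $3/2$ and equal to $1$ on $\supp g_j$, and set $\psi_k=\tilde\chi e^{ik\cdot(t,x)}$. Then $g_j=\sum_k\psi_kc_k$, and Leibniz's rule gives
\[
[\psi_k]\leq C\sum_{m\geq0}|k|^m(m!)^{-5/3}\leq Ce^{C|k|^{3/5}}.
\]
By Lemma \ref{Lem-Obs},
\[
\Big|\int_0^T\!\!\int_\Omega g_j\,\varphi\Big|\leq C\sum_ke^{C|k|^{3/5}-c|k|^{2/3}}\ \norm\varphi_{L^2(\mathcal O\times V_j)} .
\]
The series converges, and \eqref{Goal} follows. \qed

\section{Proof of Theorems \ref{Thm-Main} and \ref{Thm-BU}}\label{Sec-Main}

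\subsection{Strategy}

Let $u$ be as in Theorem \ref{Thm-BU}, with $x_0=0$, and set $R(t)=\rho+\lambda(T-t)_+$. We replace $u$ by
\[
\iint\eta(t',x')\,u(t+t',x+x')\,dt'\,dx',
\]
where $\eta$ is a mollifier of Gevrey class $3/2$ supported in $(0,\varepsilon)\times B_\varepsilon$. This only changes $\rho$ into $\rho-2\varepsilon$. We may thus assume that $u$ is regular, vanishes for $t\geq T$, and satisfies on each compact subset of $\mathcal D$ an estimate
\begin{equation}\label{Gevrey-u}
\norm{\partial^\alpha u(t,x)}_{L^2(V)}\leq C^{1+|\alpha|}(|\alpha|!)^{3/2}.
\end{equation}

We begin with a consequence of Theorem \ref{Thm-Planar} and Galilean invariance.

\begin{lemma}\label{Lem-Trapezoid}
Let $0\leq t_1<T$. A regular solution $U$ of $\partial_tU+v_1\partial_\sigma U-\Delta U=0$ in the region $\{(t,\sigma)\in\R^2\ |\ t>t_1,\ |\sigma|<R(t)\}$ which vanishes for $t\geq T$ is zero.
\end{lemma}

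\begin{proof}
Let $(t_2,\sigma_2)$ be a point of the region with $t_2<T$, and let $c=-\lambda\sigma_2/R(t_2)\in(-1,1)$. For $t\in[t_2,T]$ we have $\sigma_2+c(t-t_2)=\sigma_2R(t)/R(t_2)$, so this segment lies in the region. Hence $U(t,\sigma+c(t-t_2),v+ce_1)$ solves the same equation in a rectangle containing $[t_2,T]\times\{\sigma_2\}$, with velocity domain $V-ce_1$. This domain is convex and contains the origin, so \eqref{Hyp} holds for the drift $v_1$. After extension by zero to later times, Theorem \ref{Thm-Planar} gives $U(t_2,\sigma_2)=0$.
\end{proof}

For $d=1$, this is Theorem \ref{Thm-BU}. For $d\geq2$, we cannot produce one-dimensional solutions by integrating over hyperplanes, because they leave $\mathcal D$. Instead, we continue $u$ holomorphically along the spheres $|x|=\mathrm{const}$ and integrate over imaginary transverse directions. This gives the following result.

\begin{proposition}\label{Prop-Spheres}
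Let $d\geq2$ and $0\leq t_1<T$. If $u$ vanishes on $(t_1,\infty)\times B_\varepsilon$ for some $\varepsilon>0$, then $u=0$ in $\mathcal D\cap\{t>t_1\}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{Thm-BU} for $d\geq2$]
Let $t_*\in[0,T]$ be the smallest time such that $u=0$ in $\mathcal D\cap\{t>t_*\}$, and suppose that $t_*>0$. By Proposition \ref{Prop-Local}(a), $u$ vanishes near $(t_*,0)$. Proposition \ref{Prop-Spheres} then applies with some $t_1<t_*$, a contradiction.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{Thm-Main}]
Let $u$ solve \eqref{Eq-Control} with $u(T)=0$. We extend it by zero for $t>T$ and view it as a periodic function of $x\in\R^d$. It is then a solution in $(0,\infty)\times B$ for every ball $B$ which does not meet the lift of $O$. By Theorem \ref{Thm-BU} with $\lambda=0$, it vanishes there. By continuity in time, $u_0=0$ on $B\times V$. Hence $\supp_xu_0\subset\overline O$.
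\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor-Approx}]
By the finite speed of propagation, reachable states vanish outside $\{\dist(x,O)<T\}\times V$.

Conversely, let $\varphi_T$ annihilate all reachable states. By \eqref{Duality}, $\varphi=0$ on $(0,T)\times\omega$. By Lemma \ref{Lem-Obs} and the density of Gevrey test functions, $\varphi=0$ on $[0,T]\times O\times V$. Thus $\varphi(T-t,x,-v)$ is a solution of \eqref{Eq-General} which vanishes on $O$ at time $T$. Theorem \ref{Thm-BU} with $\lambda=1$ gives $\varphi_T=0$ on $\{\dist(x,O)<T\}\times V$.

The last assertion follows because the level set $\{\dist(x,O)=T\}$ has measure zero.
\end{proof}

\subsection{Holomorphic extension along spheres}

Let $d\geq2$, and let $k$ be a polynomial of degree $m$ in the entries of a $d\times d$ matrix. Since the equation is invariant under simultaneous rotations of $x$ and $v$,
\begin{equation}\label{Def-w}
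w(t,x,v)=\int_{SO(d)}k(g)\,u(t,gx,gv)\,dg
\end{equation}
is a regular solution in $\mathcal D$. We expand it in spherical harmonics with respect to $x$:
\[
w(t,x)=\sum_{\ell\geq0}p_\ell(t,|x|^2,x).
\]
Here $p_\ell(t,q,\cdot)$ is a homogeneous harmonic polynomial of degree $\ell$ with values in $H^2\cap H^1_0(V)$, and it depends smoothly on $t>0$ and $q\in(0,R(t)^2)$.

\begin{lemma}\label{Lem-Entire}
The series $W(t,q,z)=\sum_\ell p_\ell(t,q,z)$ converges in $H^2(V)$, with all its derivatives, locally uniformly for $t>0$, $0<q<R(t)^2$ and $z\in\C^d$.
\end{lemma}

\begin{proof}
\emph{Step 1: angular regularity in $v$.} Let $\Pi_\ell$ be the orthogonal projection of $L^2(V)$ onto the spherical harmonics in $v$ of degree at least $\ell$. It commutes with the Dirichlet Laplacian, we have $-\Delta\geq\ell^2$ on its range, and $\Pi_\ell v_j=\Pi_\ell v_j\Pi_{\ell-1}$. The equation therefore gives, for $\ell\geq1$,
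\[
\ell^2\norm{\Pi_\ell u}\leq\norm{\Delta\Pi_\ell u}\leq\norm{\Pi_{\ell-1}\partial_tu}+\sum_{j}\norm{\Pi_{\ell-1}\partial_{x_j}u},
\]
with norms in $L^2(V)$. The same holds for the derivatives of $u$. Iterating,
\[
\norm{\Pi_\ell\partial^\gamma u}\leq(d+1)^\ell(\ell!)^{-2}\max_{|\alpha|=\ell}\norm{\partial^{\alpha+\gamma}u}.
\]
With \eqref{Gevrey-u}, it follows that $\norm{\Pi_\ell\partial^\gamma u}_{H^2(V)}=O(A^{-\ell})$ for every $A>1$ and every $\gamma$, locally uniformly in $\mathcal D$.

\smallskip
\noindent\emph{Step 2: transfer to $x$.} Let $\ell>m$, and let $\tilde w$ be defined by \eqref{Def-w} with $\tilde u=u-\Pi_{\ell-m}u$ in place of $u$. For $g'\in SO(d)$,
\[
\tilde w(t,g'x,v)=\int_{SO(d)}k(gg'^{\top})\,\tilde u(t,gx,gg'^{\top}v)\,dg
\]
is a polynomial of degree less than $\ell$ in the entries of $g'$. The harmonics of degree $\ell$ are spanned by the functions $((e+ie')\cdot x)^\ell$, with $e,e'$ orthonormal. Averaging over the rotations of the plane $(e,e')$ shows that $\tilde w$ is orthogonal to each of them on every sphere $|x|=\mathrm{const}$.

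Hence $p_\ell$ is unchanged when $u$ is replaced by $\Pi_{\ell-m}u$. By Step 1, $p_\ell(t,q,\cdot)$ and each of its derivatives in $(t,q)$ are $O(A^{-\ell})$ in $L^2(\mathbb S^{d-1};H^2(V))$, for every $A$, locally uniformly in $(t,q)$. Finally, a homogeneous harmonic polynomial $p$ of degree $\ell$ satisfies $|p(z)|\leq C^{\ell+1}|z|^\ell\norm p_{L^2(\mathbb S^{d-1})}$ on $\C^d$. The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{Prop-Spheres}}

Let $t>t_1$. By assumption, $W(t,q,\cdot)=0$ for $q<\varepsilon^2$, so we may extend $W$ smoothly by zero to $q\leq0$. Since $w(t,x)=W(t,|x|^2,x)$, the function
\[
\Big(\partial_t+\sum_{j=1}^dv_j(\partial_{z_j}+2z_j\partial_q)-\Delta\Big)W
\]
vanishes when $z$ is real and $z\cdot z=q>0$. It is entire in $z$, so it also vanishes at the points $z=\sqrt q\,(\cos\phi\,e_1+\sin\phi\,e')$, for all $\phi\in\C$ and all real unit vectors $e'\perp e_1$. These include all points $z=(\sigma,iy)$ with $(\sigma,y)\in\R\times\R^{d-1}$ and $\sigma^2-|y|^2=q$.

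For $|\sigma|<R(t)$ and $y=(y_2,\dots,y_d)\in\R^{d-1}$, we set
\[
\tilde W(t,\sigma,y)=W\big(t,\sigma^2-|y|^2,(\sigma,iy)\big).
\]
This function is smooth, vanishes for $|y|\geq|\sigma|$, and by the above satisfies
\[
\partial_t\tilde W+v_1\partial_\sigma\tilde W-i\sum_{j=2}^dv_j\partial_{y_j}\tilde W-\Delta\tilde W=0 .
\]
Its moments $U_\alpha(t,\sigma)=\int y^\alpha\,\tilde W\,dy$ are smooth with values in $H^2\cap H^1_0(V)$. They vanish for $t\geq T$ and solve the triangular system
\[
\partial_tU_\alpha+v_1\partial_\sigma U_\alpha-\Delta U_\alpha=-i\sum_{j=2}^d\alpha_jv_jU_{\alpha-e_j}.
\]
By Lemma \ref{Lem-Trapezoid} and induction on $|\alpha|$, all of them are zero. Since $\tilde W$ has compact support in $y$, we get $\tilde W=0$.

Taking $y=0$, we find that
\[
\int_{SO(d)}k(g)\,u(t,\sigma ge_1,g\,\cdot)\,dg=0\qquad(t>t_1,\ |\sigma|<R(t)).
\]
This holds for every polynomial $k$. By the Stone--Weierstrass theorem, the continuous map $g\mapsto u(t,\sigma ge_1,g\,\cdot)$ from $SO(d)$ to $L^2(V)$ is zero. Hence $u=0$ in $\mathcal D\cap\{t>t_1\}$. \qed

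\section{Further comments}\label{Sec-Further}

\subsection{Dense projections}\label{Sec-Dense}

If $O$ has full measure, then \eqref{Eq-Control} is obviously null controllable from $O\times V$. On the other hand, every nonempty open set $O\neq\T^d$ is the projection of an open set $\omega$ from which null controllability fails in every time.

To see this, write $O$ as an increasing union of nonempty open sets $O_j$ with $\overline{O_j}\subset O$. We construct $1=\varepsilon_1>\varepsilon_2>\dots>0$ inductively. Let $\omega_j=\bigcup_{l\leq j}O_l\times B_{\varepsilon_l}$. By Theorem \ref{Thm-Main} and duality, there is an adjoint solution $\varphi_j$ on $(0,j)\times\Omega$ with
\[
\norm{\varphi_j(0)}_{L^2(\Omega)}=1,\qquad\norm{\varphi_j}_{L^2((0,j)\times\omega_j)}\leq1/j .
\]
Choose $\varepsilon_{j+1}$ so that the norm of $\varphi_j$ on $(0,j)\times\T^d\times B_{\varepsilon_{j+1}}$ is at most $1/j$. For $\omega=\bigcup_j\omega_j$, the sequence $(\varphi_j)$ violates the observability inequality in every time.

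\subsection{Other drifts and velocity domains}

Assumption \eqref{Hyp} holds for $V=(-1,1)$ and $b(v)=v^\gamma$, for every integer $\gamma\geq1$. The second inclusion in \eqref{Inclusions} is therefore valid for the whole family of equations considered in \cite{B,BHHR}, with Dirichlet conditions. For $\gamma=2$ this strengthens the result of \cite{K}: no initial datum which is nonzero outside $\overline O\times V$ can be steered to zero.

Assumption \eqref{Hyp} also holds for $b(v)=v_1$ on any smooth bounded convex domain $V\subset\R^d$ containing the origin. Averaging in $x_2,\dots,x_d$ then shows that \eqref{Eq-Control} is never null controllable on $\T^d\times V$ when $O$ misses a slab $\{x_1\in I\}$. Section \ref{Sec-Main} uses rotations in an essential way, and we do not know whether Theorem \ref{Thm-BU} holds for all such domains. Velocities on a sphere are not covered either, since no inequality like \eqref{Escape} is available at an interior maximum of the drift.

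\end{document}
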